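\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Geodesics of step 4]{The Regularity of Subriemannian Geodesics in Carnot Groups of Step 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In Carnot groups of step 4, every subriemannian geodesic is shown to be of class $C^{1,\alpha}$ in the interior of its domain for all $\alpha<1/3$. The exponent is sharp: we construct a geodesic which is not $C^{1,\alpha}$ for any $\alpha>1/3$. Nonsmooth geodesics of step 4 occur already in rank 3. This completes the list of ranks and steps in which all geodesics are smooth.
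\end{abstract}

\maketitle

\section{Introduction}

This paper is about the smoothness problem for subriemannian geodesics. Tan and Yang \cite{TY} proved that all geodesics are smooth in Carnot groups of step at most 3. We treat step 4. Smoothness fails there, and what remains of it is H\"older continuity of the velocity, with critical exponent $1/3$.

We begin with the terminology, for which see \cite{Mo1}. A Carnot group $\G$ of step $r$ is a simply connected Lie group whose algebra splits as
\[
V^1\oplus\cdots\oplus V^r,\qquad [V^1,V^i]=V^{i+1},\qquad V^{r+1}=0.
\]
Its rank is $\dim V^1$. A curve is horizontal if its left-translated velocity lies in $V^1$. An inner product on $V^1$ gives a length to such curves, and hence a distance to $\G$. A minimizer is a horizontal curve which realizes the distance between its ends, and a geodesic is a curve which does so locally. Statements on regularity always refer to the parametrization by arc-length. Geodesics which solve the Hamiltonian equations are called normal and are smooth. The others are critical points of the end-point mapping, and they satisfy no such equation.

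Geodesics of the second kind were discovered by Montgomery \cite{Mo2}. Many more were found by Liu and Sussmann \cite{LS}, and Gol\'e and Karidi \cite{GK} gave one in a Carnot group. All these examples are smooth. The theorem of Tan and Yang rests on the Goh condition and on a reduction to Carnot subgroups; another proof of smoothness in step 3 is in \cite{LLMV}. Leonardi and Monti \cite{LM} proved smoothness for Carnot groups of rank 2 and step 4, and \cite{BCJPS} gives $C^1$ regularity for all structures of rank 2 and step at most 4. In general, geodesics have no corners \cite{HL}, they have tangent lines along a sequence of scales \cite{MPV}, and their velocities are H\"older continuous in an integral sense \cite{LZ}.

The first nonsmooth minimizer was found by Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo \cite{CJ}. Interior singularities, also in Carnot groups, were obtained in \cite{RSS}. Recently Cavallucci, Le Donne and Nicolussi Golo \cite{CLN} constructed a minimizer which is not $C^2$ in a Carnot group of rank 2 and step 5. This leaves step 4, in rank at least 3, as the only undecided case. As far as we know, the literature contains neither a nonsmooth geodesic nor a modulus of continuity for the velocity in this case. We prove the following.
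\begin{itemize}
\item[(A)] The free Carnot group of rank 3 and step 4 contains a minimizer which is not smooth at an interior point (Theorem \ref{rank3}). Hence, for $k\ge2$, all geodesics of all Carnot groups of rank $k$ and step $r$ are smooth if and only if $r\le3$ or $(k,r)=(2,4)$ (Corollary \ref{class}).
\item[(B)] In every Carnot group of step 4, every geodesic is $C^{1,\alpha}$ in the interior of its domain for all $\alpha<1/3$ (Theorem \ref{general}).
\item[(C)] Some Carnot group of step 4 contains a minimizer which is not $C^{1,\alpha}$ near an interior point for any $\alpha>1/3$ (Theorem \ref{sharp}).
\end{itemize}

The exponent arises as follows. If a curve turns by an angle $\eps$ in time $\tau$, straightening it saves a length of order $\tau\eps^2$. In step 4 the end-point can then be restored by small loops, at a cost equal to the cube root of the error. We show that, in the directions where this cost is really incurred, the error can be brought down to about $\tau^4\eps^3$. Saving and cost balance when $\eps=\tau^{1/3}$. Cutting a curve and correcting it by loops is the method of \cite{LM,HL,MPV}. The new ingredient is a variation built from a finite tree of wavelet coefficients of the velocity, on which the Goh condition makes the second variation cancel.

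Our examples use integrals of squared constraints and a peak estimate, as do \cite{LS,CJ,RSS,CLN}. The use of an Euler equation in integrated form as a constraint is taken from \cite{CLN}. What is new is that step 4 can imitate such functionals of any degree, up to an error which is cubic in the energy of the deviation.

There are five sections. Section 2 computes the variation of the end-point and the cost of correcting it. Section 3 estimates the oscillation of the velocity of a minimizer. Section 4 contains the tools for proving that a given curve is minimizing. The main theorems are proved in Section 5.

\section{Horizontal Curves and Variations of the End-Point}

\subsection{Basic Facts}
Write $V=V^1$. A Lipschitz curve $\gamma$ in $V$ has a horizontal lift $\Upsilon$, defined up to left translation by $\Upsilon^{-1}\dot\Upsilon=\dot\gamma$. The two curves have the same length and regularity, and we often identify them. We use three standard facts.

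\begin{itemize}
\item[(F1)] For $\xi\in V^i$, the point $\exp\xi$ is at distance at most $C|\xi|^{1/i}$ from the identity.
\item[(F2)] A Carnot group of rank at most $k$ and step at most $r$ is the image of the free Carnot group of rank $k$ and step $r$ under a homomorphism which is an orthogonal projection on the first layer. Its minimizers therefore lift to minimizers with the same regularity.
\item[(F3)] Consider curves in $V$ with a fixed initial point. Say that a quantity computed along the curve has \emph{weight} at most $j$ if it is a linear combination of $1$ and of iterated integrals of the coordinates of order at most $j$. Coordinates have weight one, weights add under products, and integration against the differential of a coordinate raises the weight by one. In the free group of step 4, the final value of a quantity of weight at most 4 depends only on the end-point of the lift \cite{Chen}.
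\end{itemize}

\subsection{Variations and Their Correction}\label{ss:var}
Let $\G$ have step at most 4, and let $\gamma:[0,\ell]\to V$ be a unit speed minimizer with $\gamma(0)=0$ and $\Upsilon(0)=1$. It remains minimizing in the Carnot subgroup generated by the span of its image. So, as in \cite{TY}, we may assume that \emph{$\gamma$ spans $V$}. Put
\[
\mathfrak n=V^2\oplus V^3\oplus V^4,\qquad A_t={\rm Ad}_{\Upsilon(t)}.
\]
Note that $A_t\xi=\xi+[\gamma(t),\xi]$ for $\xi\in V^3$. The space of \emph{Goh covectors} is
\[
\Lambda=\{\lambda\in\mathfrak n^\star:\ \lambda(A_tV^2)=0\text{ for all }t\}.
\]
Fix a Euclidean norm on $\mathfrak n$ and put $|\xi|_\Lambda=\max\{\lambda(\xi):\lambda\in\Lambda,\ |\lambda|\le1\}$.

Let $\varphi:[0,\ell]\to V$ be Lipschitz and vanish at both ends, and let $\Upsilon_\varphi$ be the lift of $\gamma+\varphi$. The \emph{defect} of $\varphi$ is $\delta=\log(\Upsilon_\varphi(\ell)\Upsilon(\ell)^{-1})\in\mathfrak n$.

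\begin{lemma}\label{defect}
Put $\Omega^{m+1}=\frac1{m!}\ad_\varphi^m\big(\dot\gamma+\frac m{m+1}\dot\varphi\big)\in V^{m+1}$ and $a(t)=\int_0^t\Omega^2$. Then
\[
\delta=\int_0^\ell A_t(\Omega^2+\Omega^3+\Omega^4)\,dt+\frac12\int_0^\ell[a,\dot a]\,dt .
\]
\end{lemma}

\begin{proof}
Write $\Upsilon_\varphi=k\,\Upsilon\exp\varphi$. The formula for the differential of $\exp$ gives
\[
k^{-1}\dot k=A_t\Big((e^{\ad\varphi}-1)\dot\gamma+\Big(e^{\ad\varphi}-\frac{e^{\ad\varphi}-1}{\ad\varphi}\Big)\dot\varphi\Big)=A_t(\Omega^2+\Omega^3+\Omega^4).
\]
The only nonzero bracket in $\mathfrak n$ is $[V^2,V^2]\subset V^4$. Hence $\frac d{dt}\log k=k^{-1}\dot k+\frac12[a,\dot a]$.
\end{proof}

\begin{lemma}\label{loops}
There is a constant $C$, depending on $\gamma$, such that if $\varphi$ is supported in a sufficiently short interval and $|\delta|\le1$, then
\[
-\int\dot\gamma\cdot\dot\varphi\,dt-\frac12\int|\dot\varphi|^2dt\le C\big(|\delta|^{1/2}+|\delta|_\Lambda^{1/3}\big).
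\]
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the span of all the spaces $A_tV^2$, so that $|\delta|_\Lambda={\rm dist}(\delta,\mathfrak m)$. Since $\gamma$ spans $V$, the spaces $A_tV^3$ span $V^3\oplus V^4$. Finitely many times $t_i$ suffice to generate both spans. Perturbing them gives a second such set, disjoint from the first. A short interval misses one of the two sets, so we may assume that no $t_i$ lies in the interval supporting $\varphi$.

At each time $t_i$ insert into $\Upsilon_\varphi$ a shortest curve representing $\exp\xi_i\exp\xi_i'$, with $\xi_i\in V^2$ and $\xi_i'\in V^3$. The new end-point is $\Upsilon(\ell)$ multiplied on the left by an ordered product of $\exp\delta$ and the elements $\exp A_{t_i}\xi_i$, $\exp A_{t_i}\xi_i'$.

The space $\mathfrak m$ projects onto $V^2$. So we can choose $\xi_i=O(|\delta|)$ such that $\delta+\sum A_{t_i}\xi_i$ lies in $V^3\oplus V^4$ and is $O(|\delta|_\Lambda)$. The commutators in the product contribute an element of $V^4$ of size $O(|\delta|^2)$. As $V^3\oplus V^4$ is central in $\mathfrak n$, a choice of $\xi_i'=O(|\delta|_\Lambda+|\delta|^2)$ makes the product trivial. By (F1), the inserted curves have total length $O(|\delta|^{1/2}+|\delta|_\Lambda^{1/3})$. The lemma follows from the minimality of $\gamma$ and the inequality $|\dot\gamma+\dot\varphi|\le1+\dot\gamma\cdot\dot\varphi+\frac12|\dot\varphi|^2$.
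\end{proof}

\section{The Goh Condition and the Oscillation of the Velocity}

We keep the notation of Section \ref{ss:var}. Let $0\le\alpha<1/3$ and assume that $\dot\gamma\in C^\alpha_{\rm loc}(0,\ell)$. For $\alpha=0$ we use only $|\dot\gamma|=1$. Our aim is to increase $\alpha$.

\subsection{Relations Between Wavelet Coefficients}
Differentiating the definition of $\Lambda$, we get for almost every $t$
\begin{equation}\label{goh}
\lambda\big(A_t[\dot\gamma(t),\xi]\big)=0\qquad(\lambda\in\Lambda,\ \xi\in V^2).
\end{equation}
Let $t_0$ be such a time in a fixed compact subinterval of $(0,\ell)$. Let $\tau$ be small, and put $\eps=\tau^\alpha$ and $K=\tau^{-\eta}$, where $\eta\in(0,1)$ is chosen below. Implied constants in this section do not depend on $t_0$ or $\tau$. Write
\[
v=\dot\gamma(t_0),\qquad\gamma(t_0+\tau s)=\gamma(t_0)+\tau(sv+z(s)).
\]
Then $|z'(s)|\lesssim\eps(1+|s|)$ for $|s|\le2K$.

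For $\chi\in C_c^\infty(-1,1)$ put
\[
w(\chi)=\int\chi(s)\,\dot\gamma(t_0+\tau s)\,ds,\qquad\chi_\flat(s)=\int_{-1}^s\chi,\qquad\chi_\sharp=s\chi-\chi_\flat .
\]
We say that $\chi$ has $n$ vanishing moments if it is orthogonal to $1,s,\dots,s^{n-1}$. In that case $\chi_\flat$ and $\chi_\sharp$ have $n-1$ vanishing moments.

Fix $\lambda\in\Lambda$ with $|\lambda|\le1$, and let $B$ be the restriction of $\tau^{-1}\lambda\circ A_{t_0}$ to $V^3$. Define bilinear forms on $V$ by
\[
L(a,b)=B[a,[b,v]],\qquad S(a,b)=\lambda[v,[a,[b,v]]],\qquad J(a,b)=\lambda[[a,v],[b,v]].
\]

\begin{lemma}\label{relations}
Let $a$ and $b$ be the coefficients $w(\cdot)$ of functions with two vanishing moments, and let $\chi$ have three vanishing moments. Then
\begin{enumerate}
\item $|a|\lesssim\eps$, and $|B[a,\xi]|\lesssim\eps|\xi|$ for $\xi\in V^2$;
\item $S(a,b)-S(b,a)=O(\eps^3)$;
\item $L(w(\chi),b)+S(w(\chi_\sharp),b)-J(w(\chi_\flat),b)=O(\eps^3)$.
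\end{enumerate}
\end{lemma}

\begin{proof}
On $V^3$ we have
\begin{equation}\label{affine}
\lambda\circ A_{t_0+\tau s}=\tau\big(B+\lambda[sv+z,\,\cdot\,]\big).
\end{equation}
By \eqref{goh} at $t_0$ we have $B[v,\xi]=0$. So \eqref{goh} gives, for almost every $|s|\le1$,
\begin{equation}\label{goh2}
B[z',\xi]+s\lambda[v,[v,\xi]]+s\lambda[v,[z',\xi]]+\lambda[z,[v,\xi]]=O(\eps^2|\xi|).
\end{equation}
If $\chi$ has mean zero, then $w(\chi)=\int\chi z'$. Integrating \eqref{goh2} against a function orthogonal to $1$ and $s$ gives (1).

By the Jacobi identity and (1),
\[
B[z',[a,b]]=B[a,[z',b]]-B[b,[z',a]]=O(\eps^3).
\]
Then \eqref{goh2} with $\xi=[a,b]$ shows that $\lambda[v,[v,[a,b]]]=O(\eps^3)$. This is (2), because $S(a,b)-S(b,a)=\lambda[v,[[a,b],v]]$.

For (3) take $\xi=[b,v]$. By the Jacobi identity, \eqref{goh2} becomes
\[
L(z',b)+sS(z',b)+S(z,b)+J(z,b)=-s\lambda[v,[v,\xi]]+O(\eps^3).
\]
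Integrate against $\chi$, using $\int s\chi z'=w(s\chi)$ and $\int\chi z=-w(\chi_\flat)$.
\end{proof}

\subsection{Functions with Prescribed Quadratic Integrals}
For $f=F'$ with $F\in C_c^\infty(\R,\R^n)$, define $M(f)=(M^0,M^1,M^2,M^3)$ by
\[
M^0_{ij}=\int f_if_j,\quad M^1_{ij}=\int sf_if_j,\quad M^2_{ij}=\int F_if_j,\quad M^3_{ij}=\int f_if_j'.
\]
The first two matrices are symmetric and the last two are skew. They are additive over functions $F$ with disjoint supports. Let $U=(-2,-1)\cup(1,2)$.

\begin{lemma}\label{gram}
Given $n$ and $N$, there are $c,C>0$ with the following property. Take a quadruple of this symmetry type within distance $c$ of $(I,0,0,0)$, and any $N$ linear functionals on $C_c^\infty(U)$. Then the quadruple equals $M(F')$ for some $F\in C_c^\infty(U,\R^n)$ such that $\|F\|_{C^2}\le C$ and the functionals annihilate every $F_i'$.
\end{lemma}

\begin{proof}
First ignore the functionals. For a scalar function $H$ and $F=aH+bH'$, the matrices $M^2$ and $M^3$ equal $b\otimes a-a\otimes b$ multiplied by $\int H'^2$ and $\int H''^2$ respectively. For each pair of basis vectors use two functions $H$ for which the ratio of these integrals differs, with all supports disjoint. In this way any two skew matrices of size $c$ are realized by a function of size $O(\sqrt c)$, which contributes $O(c)$ to $M^0$ and $M^1$.

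Next choose vectors $a_k$ such that the $a_k\otimes a_k$ span the symmetric matrices and add up to $I/2$. Choose scalar functions $H_k$ supported in $(1,2)$ with $\int H_k'^2=1$, so that their supports and the mirror images are disjoint from each other and from those already used. The function
\[
\sum a_k\Big(\sqrt{\theta_k^+}\,H_k(s)+\sqrt{\theta_k^-}\,H_k(-s)\Big)
\]
contributes nothing to $M^2$ and $M^3$. It contributes $\sum(\theta_k^++\theta_k^-)a_k\otimes a_k$ to $M^0$ and $\sum s_k(\theta_k^+-\theta_k^-)a_k\otimes a_k$ to $M^1$, where $s_k=\int sH_k'^2>0$. As the $\theta_k^\pm$ vary near 1, these cover a neighbourhood of $(I,0)$.

Finally, apply this result in dimension $n(nN+1)$ to the block diagonal sum of $nN+1$ copies of the given quadruple. We obtain $nN+1$ functions with values in $\R^n$, and every combination of them with a unit vector of coefficients realizes the quadruple. One such combination satisfies the $nN$ linear conditions.
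\end{proof}

\subsection{Improvement of the Exponent}

\begin{prop}\label{improve}
There is an absolute constant $c_*\in(0,1/3)$ such that $\dot\gamma\in C^{\alpha'}_{\rm loc}(0,\ell)$ with $\alpha'=\alpha+c_*(1-3\alpha)$.
\end{prop}

\begin{proof}
Let $d\ge2/\eta$ be an integer. Let $\chi$ have $d+2$ vanishing moments and $\int\chi^2\le1$. We estimate $w(\chi)$. Implied constants may depend on $\eta$, $d$ and $\chi$, but the exponent $C_0$ below is absolute.

(1) \emph{The variation.} Let $i$ run over the words of length $|i|\le d$ in the letters $\sharp,\flat$, and let $o$ be the empty word. Applying the corresponding operations to $\chi$ gives functions $\chi_i$, each with at least two vanishing moments. Put $w_i=w(\chi_i)$ and $c_i=K^{(3-|i|)/2}$. We take
\[
\varphi(t_0+\tau s)=\tau\phi(s),\qquad\phi=\sum_if_iw_i,\qquad f_o=g_o-\chi_\flat,\qquad f_i=g_i\quad(i\ne o).
\]
Here the $g_i$ are derivatives of functions supported in $K<|s|<2K$. We require
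\begin{equation}\label{orth}
\int g_i(s)\dot\gamma(t_0+\tau s)\,ds=\int g_i'(s)\dot\gamma(t_0+\tau s)\,ds=0,
\end{equation}
and we prescribe $M(f)$ by
\begin{equation}\label{target}
M^0_{ii}=c_i,\qquad M^1_{i\sharp,i}=\frac{c_i}2,\qquad M^2_{i\flat,i}=-\frac{c_i}2,\qquad M^3_{o,\flat}=1 .
\end{equation}
The middle two conditions are for $|i|<d$. All entries not determined by these through symmetry or skew-symmetry are zero.

To see that this is possible, write $g_i(s)=(c_i/K)^{1/2}\tilde g_i(s/K)$. The $(i,j)$ entries of $M(g)$ are those of $M(\tilde g)$ multiplied by $\sqrt{c_ic_j}$ and by $1,K,K,K^{-1}$ respectively. The term $\chi_\flat$ adds only bounded amounts to $M^0_{oo}$ and $M^1_{oo}$. So \eqref{target} asks for $M(\tilde g)=(I,0,0,0)+O(K^{-1/4})$, and Lemma \ref{gram} applies when $\tau$ is small. It also gives $|g_i|\lesssim K^{1/4}$ and $\int g_i'^2\lesssim K^{-1/2}$.

By \eqref{orth} and $|w_i|\lesssim\eps$, the length saved satisfies
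\begin{equation}\label{saving}
-\int\dot\gamma\cdot\dot\varphi-\frac12\int|\dot\varphi|^2\ge\tau\Big(\frac12|w_o|^2-CK^{-1/2}\eps^2\Big).
\end{equation}

(2) \emph{The size of the defect.} By \eqref{orth} and \eqref{target},
\[
\int\Omega^2dt=\tau^2\Big(-[w_o,w_\flat]+\frac12\sum M^3_{ij}[w_i,w_j]\Big)=0 .
\]
So in Lemma \ref{defect} we may replace $A_t\Omega^2$ by $(A_t-A_{t_0})\Omega^2$. This gives
\begin{equation}\label{d1}
|\delta|\lesssim K^{C_0}\tau^3\eps .
\end{equation}

(3) \emph{The Goh components of the defect.} Let $\lambda\in\Lambda$ with $|\lambda|\le1$, and let $\Phi$ be the compactly supported primitive of $\phi$. We apply $\lambda$ to the formula of Lemma \ref{defect}. The term $\Omega^2$ contributes nothing, and $\Omega^4$ contributes $O(K^{C_0}\tau^4\eps^3)$. By \eqref{affine}, the term $\Omega^3$ contributes
\[
\frac{\tau^4}2\int\big(B+\lambda[sv+z,\,\cdot\,]\big)\big[\phi,[\phi,v+z'+\tfrac23\phi']\big]\,ds .
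\]
Here the part $B[\phi,[\phi,z'+\frac23\phi']]$ is of order $\eps^3$ up to a power of $K$, by Lemma \ref{relations}(1). Finally, $a=\tau^2[\Phi,v]$ up to terms quadratic in $\eps$. Altogether
\begin{align*}
2\tau^{-4}\lambda(\delta)&=\int\big(L(\phi,\phi)+sS(\phi,\phi)+J(\Phi,\phi)\big)ds+O(K^{C_0}\eps^3)\\
&=\sum_{|i|<d}c_i\big(L(w_i,w_i)+S(w_{i\sharp},w_i)-J(w_{i\flat},w_i)\big)\\
&\qquad+\sum_{|i|=d}c_iL(w_i,w_i)+O(K^{C_0}\eps^3),
\end{align*}
by \eqref{target} and Lemma \ref{relations}(2). The first sum is $O(K^{3/2}\eps^3)$ by Lemma \ref{relations}(3). So is the second, since $L(w_i,w_i)=O(\eps^2)$ and $K^{-d/2}\le\tau\le\eps$. Hence
\begin{equation}\label{d2}
|\delta|_\Lambda\lesssim K^{C_0}\tau^4\eps^3 .
\end{equation}

(4) \emph{Conclusion.} Lemma \ref{loops} and \eqref{saving}--\eqref{d2} give
\[
|w_o|^2\lesssim\eps^2\big(K^{-1/2}+K^{C_0}\tau^{(1-3\alpha)/3}\big).
\]
Choose $\eta=(1-3\alpha)/(3C_0+2)$. Then $|w(\chi)|\lesssim\tau^{\alpha'}$ with $\alpha'=\alpha+\eta/4$. By linearity and continuity, this holds for every $\chi$ with $d+2$ vanishing moments and every $t_0$ in the compact subinterval.

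Now let $\rho\in C_c^\infty(-1,1)$ have integral one and vanishing moments of orders $1,\dots,d+1$, and take $\chi=2\rho(2\,\cdot)-\rho$. Locally, $\dot\gamma$ is the sum of a smooth function and of the convolutions $\dot\gamma*\big(\tau_j^{-1}\chi(\cdot/\tau_j)\big)$ with $\tau_j=2^{-j}\tau_0$. The estimate for $\chi$ and $\chi'$ shows that the $j$th convolution is $O(\tau_j^{\alpha'})$ and that its derivative is $O(\tau_j^{\alpha'-1})$. Therefore $\dot\gamma\in C^{\alpha'}_{\rm loc}$.
\end{proof}

\section{Minimality of Graphs}

\subsection{Competitors}
In this section $\G$ is the free Carnot group of step 4 over $V=\R\times\R^n$, and
\[
\gamma(t)=(t,f(t)),\qquad|t|\le T.
\]
The function $f$ is fixed near $0$, its derivative is absolutely continuous, and $f(0)=f'(0)=0$. A \emph{competitor} is a unit speed curve $\zeta=(t,z):[0,\ell]\to V$ which starts at $\gamma(-T)$, is not longer than $\gamma$, and whose lift has the same ends as that of $\gamma$. Its parameter is $\sigma$. Norms $\|\cdot\|_p$ of functions along $\zeta$ refer to $d\sigma$, and $\int_\zeta$ denotes a line integral. Implied constants are independent of $T$ and $\zeta$, and $o(1)$ tends to zero with $T$, uniformly in $\zeta$.

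Let $\mathbf u(t)$ be the unit tangent of $\gamma$, and let $\nu=f'/\sqrt{1+|f'|^2}$ be its $\R^n$-component. Put
\[
e=z-f(t),\qquad E=\frac12\int_0^\ell|\dot\zeta-\mathbf u(t)|^2d\sigma=O(T).
\]
If $E=0$, then $\zeta$ is a reparametrization of $\gamma$. So \emph{$\gamma$ is the unique minimizer between its ends as soon as every competitor satisfies $E\le\theta E$ for some $\theta<1$.}

For a fixed linear form $l$ with $l(1,0)=1$, and small $T$, we have $l(\mathbf u)\ge0.99$. Therefore
\begin{equation}\label{forward}
l(\dot\zeta)\ge0.98-C|\dot\zeta-\mathbf u(t)|^2 .
\end{equation}
For $|t|\le T$ let $\sigma(t)$ be the first time at which the first coordinate of $\zeta$ equals $t$. For a function $F$ along $\zeta$ write $\hat F(t)=F(\sigma(t))$.

\begin{lemma}\label{graph}
For small $T$ the following hold.
\begin{enumerate}
\item $\|\dot e\|_2\lesssim E^{1/2}$ and $|\hat e(t)-\hat e(t')|\le\frac32\sqrt{E|t-t'|}+O(E)$. The coordinate $t$ never falls more than $O(E)$ below an earlier value.
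\item $\|\hat F\|_{L^2(-T,T)}\le\|F\|_2$ and $\int_0^{\sigma(t)}F\dot t\,d\sigma=\int_{-T}^t\hat F+O(E\|F\|_\infty)$.
\item Let $F=F(t,x)$, where $x$ is a coordinate, and let $\partial_xF$ be Lipschitz. Then
\[
\int_\zeta F\,dt=\int_{-T}^T\hat F\,dt+O(E^2\|\partial_xF\|_\infty+E^3).
\]
\item $E\le o(E)+\int_{-T}^T\hat e\cdot\nu'\,dt$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $\dot e$ is the image of $\dot\zeta-\mathbf u$ under the map $(a,b)\mapsto b-af'$, which has norm $1+o(1)$. By \eqref{forward}, a time interval on which $t$ changes by $h$ has length at most $h/0.98+O(E)$. This and the Cauchy--Schwarz inequality give (1).

Let $\bar t(\sigma)=\min(T,\max_{[0,\sigma]}t)$ and $N=\{t\ne\bar t\}$. On each component $N_i$ of $N$ the function $\bar t$ is constant and $\int_{N_i}\dot t=0$. So \eqref{forward} gives $|N|=O(E)$. Since $\int F\,d\bar t=\int\hat F\,dt$, we get (2). If $x_i$ is a value of $x$ on $N_i$, then $\int_{N_i}F(t,x_i)\dot t\,d\sigma=0$. Subtracting this from $\int_{N_i}F(t,x)\dot t\,d\sigma$ gives (3).

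Finally, $\mathbf u\cdot d\zeta=\sqrt{1+|f'|^2}\,dt+\nu\cdot de$. Therefore
\[
E=\ell-\int_\zeta\mathbf u\cdot d\zeta\le-\int_\zeta\nu(t)\cdot de .
\]
Replacing $\nu(t)$ by $\nu(\bar t)$ changes the integrand only on $N$, and there by $o(1)$. An integration by parts now gives (4).
\end{proof}

\begin{lemma}\label{peak}
{\rm(1)} Let $R$ be a function along $\zeta$ with $R(0)=0$ and Lipschitz constant $O(1)$, and let $l$ be as in \eqref{forward}. Then
\[
\|R\|_\infty^3\lesssim\|R\|_2^2\lesssim\Big|\int_\zeta|R|^2dl\Big|+E^3 .
\]
{\rm(2)} Let $y=O(1)$ be a function along $\zeta$ such that $Z=\int_0^\sigma y\dot t$ vanishes at $\sigma=\ell$. If $s$ is a fixed number with $\re s>0$, then $\|ty\|_2\lesssim\|ty-sZ\|_2+E^{3/2}$.
\end{lemma}

\begin{proof}
The first inequality follows from the Lipschitz bound. By \eqref{forward},
\[
0.98\|R\|_2^2\le\int_\zeta|R|^2dl+CE\|R\|_\infty^2,
\]
and the last term is absorbed by Young's inequality.

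For (2) put $P=ty-sZ$. Then
\[
d(t|Z|^2)=\big((1+2\re s)|Z|^2+2\re(\bar ZP)\big)dt .
\]
Integrating and applying (1) to $Z$, we get $\|Z\|_2^2\lesssim\|Z\|_2\|P\|_2+E^3$.
\end{proof}

\subsection{Imitating Higher Steps}\label{ss:mon}
Take finitely many \emph{base variables}. The first is $t$. Each of the others is assigned a function of $t$ with the properties required of $f$. Let $V$ have one orthonormal coordinate $y_m$ for each monomial $m$ in the base variables of degree $1,\dots,26$. We identify the coordinates of degree one with the base variables. Let $\gamma$ be the curve on which the base variables take their assigned values and $y_m=m$.

\begin{prop}\label{imitate}
Along every competitor the following hold.
\begin{enumerate}
\item $R_m=y_m-m$ satisfies $\|R_m\|_2\lesssim E^{3/2}$ and $\|R_m\|_\infty\lesssim E$.
\item If $\deg m\le13$, then $\int_\zeta m\,dt=\int_\gamma m\,dt+O(E^3)$.
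\item Let $\beta$ be a $1$-form in the base variables, with linear coefficients, which vanishes on $\dot\gamma$. Put $P(\sigma)=\int_{\zeta|[0,\sigma]}\beta$. Then $P(\ell)=0$, $\|P\|_2\lesssim E^{3/2}$, $\|P\|_\infty\lesssim E$, and $\int_\zeta Py_m\,dt=0$ for all $m$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $l=\sum c_my_m$, where the sum is over $\deg m\le13$ and $c_t=1$. Put $p=\sum c_mc_{m'}y_{mm'}$. The function $p-l^2$ vanishes on $\gamma$, and
\[
(p-l^2)^2dl=(p^2-2pl^2)\,dl+d(l^5/5).
\]
The first term on the right integrates to a quantity of weight 4. Hence $\int_\zeta(p-l^2)^2dl=0$ by (F3), and $\|p-l^2\|_2\lesssim E^{3/2}$ by Lemma \ref{peak}. Finitely many of these functions span all the differences $Q_{m,m'}=y_{mm'}-y_my_{m'}$ with $\deg m,\deg m'\le13$. Now (1) follows by induction from
\[
R_{mm'}=Q_{m,m'}+y_mR_{m'}+m'R_m .
\]

When $m'$ is a base variable, this identity reads $R_{mm'}=Q_{m,m'}+m'R_m$. So for $\deg m\le13$ the function $R_m$ is a sum of terms $\mu Q$, where $Q$ is one of the differences above and $\mu$ is $1$ or a monomial of degree at most 11. By (F3), $\int_\zeta Q\,dt=\int_\zeta y_\mu Q\,dt=0$. Hence $\int_\zeta\mu Q\,dt=-\int_\zeta R_\mu Q\,dt=O(E^3)$. As $\int_\zeta y_m\,dt=\int_\gamma m\,dt$, we get (2).

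In (3), $P$ has weight 2 and is identically zero on $\gamma$. So (F3) gives $P(\ell)=0$ and $\int_\zeta Py_m\,db=0$ for each base variable $b$. Write $\beta=\sum c_{ab}\,a\,db$; we may assume that it is real. Then
\[
\int_\zeta P^2dt=-2\int_\zeta tP\,dP=2\sum c_{ab}\int_\zeta PQ_{t,a}\,db=O(\|P\|_2E^{3/2}),
\]
and Lemma \ref{peak} finishes the proof.
\end{proof}

\subsection{A Function with Rare Sharp Turns}
Given sequences $t_j,r_j\downarrow0$, we write
\begin{gather*}
\eps_j=t_j^7r_j,\qquad\tau_j=t_jr_j^3,\qquad J_j=\{|t-t_j|\le t_j/100\},\\
X_j(t)=\eps_j\sqrt{(t-t_j)^2+\tau_j^2},\qquad k_j=X_j''\,\mathbf 1_{J_j},\qquad k=\sum k_j .
\end{gather*}
The hyperbola $X_j$ turns by an angle of about $2\eps_j$ in a time of about $\tau_j$.

\begin{lemma}\label{profile}
There are sequences $t_j\in e^{-\pi\mathbb N}$ and $r_j$, and a $C^1$ function $x_0$ which is smooth and positive for $t\ne0$, with the following properties near $0$.
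\begin{enumerate}
\item $x_0^2=\sum_ic_i^\pm|t|^{s_i}$ for $\pm t>0$. The sum is finite and $\re s_i=16$. Also $x_0\lesssim t^8$ and $|x_0'|\lesssim|t|^7$.
\item For every $N$, $r_j/t_j^N\to0$ and $t_{j+1}/r_j^N\to0$.
\item $x_0''=(1+O(|t|))\,k+O(|t|^5)$.
\item $x_0\ge\frac34X_j$ on $J_j$, and $x_0\gtrsim|t|^9$ outside $\bigcup J_j$.
\item $t^6x_0^{-1/2}$ is integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega=\sqrt2/100$, and write $\|\cdot\|$ for the distance to $\mathbb Z$. As $\omega$ is a quadratic irrational, $\|q\omega\|\ge c/q$, and the points $q\omega$ with $N\le q\le CN$ meet every interval of length $1/N$ in $\R/\mathbb Z$. Start from a large integer $q_1$ and put $I_j=q_j\omega+[e^{-q_j^2},2e^{-q_j^2}]$. Choose $q_{j+1}\asymp e^{q_j^2}$ so that $q_{j+1}\omega$ lies in the middle third of $I_j$. The intervals are nested; let $\phi$ be their common point. Then $\|q_j\omega-\phi\|\asymp e^{-q_j^2}$.

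For $q_j<q<q_{j+1}$ we have $\|q\omega-\phi\|\gtrsim1/q$. To see this, compare $q$ with $q_j$ when $q\le ce^{q_j^2}/4$, and with $q_{j+1}$ otherwise.

Define
\[
\rho(\theta)=\sqrt{\sin^2\theta+\sin^2(\omega\theta+\pi\phi)},\qquad y=\sqrt{\sin^2\theta+\rho^6},\qquad g=\rho y .
\]
Put $x_0=t^8g(\log t)$ for $t>0$ and $x_0=t^8$ for $t\le0$. Let $t_j=e^{-\pi q_j}$ and $r_j=\rho(-\pi q_j)\asymp e^{-q_j^2}$. Then (2) holds. So does (1), because $g^2$ is a trigonometric polynomial and $g'$ is bounded.

Fix $q$, and put $r=\rho(-\pi q)$ and $s=\theta+\pi q$ with $|s|\le\pi/2$. We have $\rho\ge|\sin s|$ and $\rho\ge r-\omega|s|$. Hence $\rho\ge0.97r$ and $\rho\asymp|s|+r$. On $J_j$ this gives
\[
x_0\ge0.92\,t_j^8\cdot0.97\,r_j\cdot0.91\sqrt{(t/t_j-1)^2+r_j^6}\ge\tfrac34X_j .
\]
Outside the $J_j$ we have $\rho\gtrsim1/q$, and $g\ge\rho^4$. This proves (4). Since $g\ge\rho|\sin s|$, the integral of $g^{-1/2}$ over $|s|\le\pi/2$ is $O(1+|\log r|)=O(q^2)$, which proves (5).

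For (3), use $|\rho'|+|y'|\lesssim1$, $|\rho''|\lesssim1/\rho$ and $y\lesssim\rho$. Differentiating $y$ as the norm of the vector $(\sin s,\rho^3)$, we find
\[
g''=\rho\,\frac{(\rho^3\cos s-3\rho^2\rho'\sin s)^2}{y^3}+O(1).
\]
The main term is $O(\rho^7/y^3)=O(r^{-2})$. If $q$ is not one of the $q_j$, this is $O(q^2)=O(1/t)$. If $q=q_j$ and $|s|\ge r^{7/3}$, the main term is $O(1)$, and $k_j=O(t^6)$. If $q=q_j$ and $|s|\le r^{7/3}$, it equals $(1+O(r))\,r^7(s^2+r^6)^{-3/2}=(1+O(r))\,t^{-6}k_j$. Now (3) follows from $x_0''=t^6(56g+15g'+g'')$.
\end{proof}

\section{Subriemannian Geodesics of Step 4}

\begin{theorem}[Rank 3 Case]\label{rank3}
Let $\G$ be the free Carnot group of rank 3 and step 4. For $0\le c\le1$ and small $T$, the lift of
\[
\gamma(t)=(t,\ t^2,\ c\,t_+^3),\qquad|t|\le T,\qquad t_+=\max(t,0),
\]
is the unique minimizer between its ends. For $c>0$ it is not $C^3$ at $t=0$.
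\end{theorem}

\begin{proof}
Call the coordinates $(t,u,v)$ and let $\zeta$ be a competitor. Then $e=(q,y)$ with $q=u-t^2$ and $y=v-ct_+^3$. Since $q^2dt=(u^2-2ut^2)dt+d(t^5/5)$, fact (F3) gives $\int_\zeta q^2dt=0$. By Lemma \ref{peak}, $\|q\|_2\lesssim E^{3/2}$.

Put $X=\int_0^\sigma v\dot t$ and $Z=\int_0^\sigma y\dot t$, and let
\[
P=tv-4X=ty-4Z .
\]
By (F3), $Z$ and $P$ vanish at both ends of $\zeta$. By Lemma \ref{graph}(1), $\dot P=t\dot y-3y\dot t$ satisfies $\|\dot P\|_2\lesssim E^{1/2}$.

Using $dX=v\,dt$ and $dP=t\,dv-3v\,dt$, one checks the identity
\begin{equation}\label{identity}
-7uv^2dt+4tv^2du-20Xv\,du=P^2dt-3qv\,dP-5qP\,dv+dF,
\end{equation}
where $F=5qvP-16tX^2-tv^2q$. Indeed, substituting $u=t^2+q$ turns the left side into
\[
(t^2v^2-40tXv)\,dt-7qv^2dt+(5vP-tv^2)\,dq .
\]
The first term here is $P^2dt-d(16tX^2)$, and $d(tv^2)=7v^2dt+2v\,dP$.

The left side of \eqref{identity} integrates to a quantity of weight 4, so it has the same integral along $\zeta$ and $\gamma$. The same is true of $dF$, and $P$ and $q$ vanish on $\gamma$. Therefore
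\[
\int_\zeta P^2dt=\int_\zeta(3qv\,dP+5qP\,dv)=O(E^2+E^{3/2}\|P\|_2).
\]
The two parts of Lemma \ref{peak} give $\|P\|_2\lesssim E$ and then $\|ty\|_2\lesssim E$. The components of $\nu'$ are $O(1)$ and $O(|t|)$. So Lemma \ref{graph} gives
\[
E\le o(E)+C\int_{-T}^T(|\hat q|+|t\hat y|)\,dt\le o(E)+CT^{1/2}E .
\]
Hence $E=0$ for small $T$. Finally, $t$ has nonzero derivative with respect to arc-length. If the arc-length parametrization were $C^3$, then $ct_+^3$ would be a $C^3$ function of $t$.
\end{proof}

\begin{coro}\label{class}
Let $k\ge2$. All geodesics of all Carnot groups of rank $k$ and step $r$ are smooth if and only if $r\le3$ or $(k,r)=(2,4)$.
\end{coro}

\begin{proof}
Smoothness holds for $r\le3$ by \cite{TY,LLMV}, and for $(k,r)=(2,4)$ by \cite{LM}. There is a nonsmooth minimizer for $(k,r)=(2,5)$ by \cite{CLN}, and for $(k,r)=(3,4)$ by Theorem \ref{rank3}. By (F2), these two examples lift to the free groups of all the remaining ranks and steps.
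\end{proof}

\begin{theorem}[General Case]\label{general}
In a Carnot group of step 4, every geodesic is of class $C^{1,\alpha}_{\rm loc}$ in the interior of its domain for all $\alpha<1/3$.
\end{theorem}

\begin{proof}
The statement is local, so we may take a minimizer as in Section \ref{ss:var}. Apply Proposition \ref{improve} repeatedly, starting from $\alpha_0=0$. The exponents $\alpha_{n+1}=\alpha_n+c_*(1-3\alpha_n)$ converge to $1/3$.
\end{proof}

\begin{theorem}[Sharpness]\label{sharp}
There is a Carnot group of step 4 with a minimizer which, near some interior point, is not of class $C^{1,\alpha}$ for any $\alpha>1/3$.
\end{theorem}

\begin{proof}
We apply Section \ref{ss:mon}, with the notation of Lemma \ref{profile}. The base variables are $t$, $x$, and the real and imaginary parts of complex variables $h_i$ and $W_i$. With $n_i=s_i+11$, the functions assigned to them are $x_0$ and
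\[
h_i^0=c_i^\pm|t|^{s_i}/t,\qquad W_i^0=\int_0^1a^{n_i-1}x_0(at)\,da .
\]
They satisfy
\begin{equation}\label{odes}
x_0^2=\sum th_i^0,\qquad t(h_i^0)'=(s_i-1)h_i^0,\qquad t(W_i^0)'+n_iW_i^0=x_0 .
\end{equation}
The second derivatives of $h_i^0$ and $W_i^0$ are $O(t^6)$, and $x_0''$ is integrable.

By Lemma \ref{profile}(3), $x_0'$ changes by at least $c\eps_j$ on $[t_j-\tau_j,t_j+\tau_j]$. For $\alpha>1/3$ we have
\[
\eps_j/\tau_j^\alpha=t_j^{7-\alpha}r_j^{1-3\alpha}\to\infty .
\]
So $\gamma$ is not $C^{1,\alpha}$ near $0$, either as a graph or by arc-length.

It remains to prove that $\gamma$ is minimizing. Take $T$ small with $\log T\in\frac\pi2+\pi\mathbb Z$. Each $J_j$ then lies inside or outside $[-T,T]$, and we consider only those inside. Suppose that a competitor has $E>0$. Write
\[
\xi=x-x_0(t),\qquad H_i=h_i-h_i^0(t),\qquad U_i=W_i-W_i^0(t),\qquad D=x^2-x_0(t)^2 .
\]

(1) \emph{A quadratic constraint.} Apply Proposition \ref{imitate}(3) to $t\,dh_i-(s_i-1)h_i\,dt$. Its integral is $tH_i-s_i\int_0^\sigma H_i\dot t$, so Lemma \ref{peak}(2) gives $\|tH_i\|_2\lesssim E^{3/2}$. Next apply the proposition to $d(x^2-\sum th_i)$. Together with Lemma \ref{peak}(1) we get
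\begin{equation}\label{square}
\|tH_i\|_2+\|D\|_2\lesssim E^{3/2},\qquad\|tH_i\|_\infty+\|D\|_\infty\lesssim E .
\end{equation}

By Proposition \ref{imitate}(2) and Lemma \ref{graph}(3), $\int t^4\hat\xi\,dt=O(E^2)$. We also have the pointwise inequalities
\[
|\xi|\le2\big||x|-x_0\big|-\xi,\qquad\big||x|-x_0\big|\le|D|^{2/3}x_0^{-1/3}.
\]
So H\"older's inequality and Lemma \ref{profile}(5) give
\begin{equation}\label{Gamma}
\int_{-T}^Tt^4|\hat\xi|\,dt\lesssim\|D\|_2^{2/3}\Big(\int_{-T}^Tt^6x_0^{-1/2}dt\Big)^{2/3}+E^2=o(E).
\end{equation}

(2) \emph{A cubic constraint.} Let $P_i$ be the integral of $t\,dW_i+(n_iW_i-x)dt$, to which Proposition \ref{imitate}(3) applies. Put $p_i=t^{11}h_i^0(t)$. By \eqref{odes},
\[
d(tp_iW_i)=p_i(dP_i+x\,dt),\qquad p_i'=(s_i+10)\,t^{10}h_i^0 .
\]
Hence
\[
\int_\zeta p_ix\,dt-\int_\gamma p_ix\,dt=(s_i+10)\int_\zeta P_i\,t^{10}h_i^0\,dt .
\]
Write $t^{10}h_i^0=y_m-R_m-t^{10}H_i$ with $m=t^{10}h_i$, taking real and imaginary parts. The term $y_m$ contributes zero, and the other two contribute $O(E^3)$.

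Now $\sum p_i=t^{10}x_0^2$, and Proposition \ref{imitate}(2) applies to $t^{10}x^3$. It follows that the function
\[
F(t,x)=t^{10}\big(\tfrac13x^3-x_0^2x+\tfrac23x_0^3\big)=\tfrac13t^{10}(x-x_0)^2(x+2x_0)
\]
has $\int_\zeta F\,dt=O(E^3)$. Since $\partial_xF=t^{10}D=O(E)$, Lemma \ref{graph}(3) gives
\begin{equation}\label{cubic}
\int_{-T}^T\hat F\,dt=O(E^3).
\end{equation}

(3) \emph{Only the turns matter.} Let $Z_i(t)=\int_{-T}^t(\hat\xi-(n_i-1)\hat U_i)$. From $\|P_i\|_\infty\lesssim E$ and Lemma \ref{graph}(2) we get $t\hat U_i=Z_i+O(E)$. Thus
\[
tZ_i'+(n_i-1)Z_i=t\hat\xi+O(E).
\]
Integrating this from $0$, with $\re n_i=27$, and using \eqref{Gamma}, we obtain $|Z_i|\lesssim t^{-4}E$. Therefore $|\hat U_i|+|\hat H_i|\lesssim|t|^{-5}E$.

We now examine the components $e_m$ and $\nu_m$ in Lemma \ref{graph}(4).
\begin{itemize}
\item If $m$ is a power of $t$, then $|\hat e_m|\lesssim E$ and $|\nu_m'|\lesssim1+k$.
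\item If $m=x$, then $\hat e_m=\hat\xi$ and $\nu_m'=(1+o(1))k+O(|t|^5)$.
\item For every other $m$, $|\hat e_m|\lesssim|t|^{-5}E+T|\hat\xi|$ and $|\nu_m'|\lesssim|t|^5+k$.
\end{itemize}
Moreover $\int t^{-5}k\lesssim\sum t_j^2r_j=o(1)$. With \eqref{Gamma} we conclude that
\begin{equation}\label{gain}
E\le o(E)+\sum_j\int k_j\big(\hat\xi+o(1)|\hat\xi|\big)dt .
\end{equation}
Put $G_j=\int k_j|\hat\xi|\,dt$.

(4) \emph{At most one turn matters.} Suppose that $E\ge r_j^3$, and let $b=\sup_{J_j}|\hat\xi|$. By Lemma \ref{graph}(1), either $b\lesssim E$, or $|\hat\xi|\ge b/4$ on a subinterval of $J_j$ of length at least $c\min(t_j,b^2/E)$. In both cases \eqref{Gamma} gives $b\lesssim t_j^{-5}E^{2/3}$. Hence $G_j\lesssim\eps_jb\lesssim t_j^2E$.

Suppose that $E\le r_j^{20}$. For $t\ge t_j/2$ we have $x_0\gtrsim r_j^5$, by Lemma \ref{profile}(2) and (4). So $x\ne0$ there, by \eqref{square}. After first reaching $J_j$, the competitor stays in $t\ge t_j/2$, and it ends with $x>0$. Hence $\hat x>0$ and $|\hat\xi|\lesssim r_j^{-5}|\hat D|$ on $J_j$. Since $k_j\le r_j^{-2}$, we get $G_j\lesssim r_j^{-7}E^{3/2}\le r_j^3E$.

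The indices of these two kinds contribute $o(E)$ to \eqref{gain}. So there must be an index $j$ with
\[
r_j^{20}<E<r_j^3 .
\]
It is unique by Lemma \ref{profile}(2), and \eqref{gain} holds with this single term.

(5) \emph{We have $\hat x>-x_0$ on $J_j$.} Otherwise $\hat\xi(t_*)\le-2x_0(t_*)\le-\frac32X_j(t_*)$ at some $t_*\in J_j$. By Lemma \ref{graph}(1),
\[
\hat\xi(t)\le-\tfrac32X_j(t_*)+\tfrac32\sqrt{E|t-t_*|}+O(E).
\]
Direct integration gives $\int_\R X_j''=2\eps_j$ and $\int_\R X_j''|t-t_*|\,dt=2X_j(t_*)$. All but a fraction $o(1)$ of the first integral comes from $J_j$. Put $Y=\eps_jX_j(t_*)$. Then \eqref{gain} and the Cauchy--Schwarz inequality give
\[
E\le o(E)+(3+o(1))\sqrt{EY}-(3-o(1))Y\le\big(\tfrac34+o(1)\big)E,
\]
which is impossible.

(6) \emph{Conclusion.} By (5), $\hat F\gtrsim t_j^{10}|\hat\xi|^3$ on $J_j$. We bound the negative part of $\hat F$ elsewhere.

On the intervals $J_i$ with $i>j$ we have $|\hat F|\lesssim t_{j+1}^{10}\le r_j^{60}\le E^3$. At the remaining points, $F$ is negative only if $x<-2x_0$, and then $|F|\le t^{10}D^2/x_0$. There $t^{10}/x_0\lesssim1+r_{j-1}^{-4}\lesssim t_j^{-1}$, by Lemma \ref{profile}(4) and (2). So \eqref{square} and \eqref{cubic} yield
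\[
\int_{J_j}|\hat\xi|^3dt\lesssim t_j^{-11}E^3 .
\]
Finally, $\|k_j\|_{L^{3/2}}\lesssim\eps_j\tau_j^{-1/3}=t_j^{20/3}$. By H\"older's inequality, $G_j\lesssim t_j^3E=o(E)$. This contradicts \eqref{gain}.
\end{proof}

\begin{remark}
Theorems \ref{general} and \ref{sharp} do not decide the borderline exponent $\alpha=1/3$. Theorem \ref{general} also says nothing about the two ends of a geodesic, because the variation of Proposition \ref{improve} needs room on both sides of $t_0$. The group of Theorem \ref{sharp} has very large rank, and we do not know the critical exponent in rank 3. The minimizers of Theorem \ref{rank3} all coincide for $t\le0$, so a continuum of geodesics can branch from a single one in rank 3 and step 4.
\end{remark}

\end{document}
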